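\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\Hy{\mathbb H}
\newcommand\one{\mathbf 1}
\newcommand\Isom{\operatorname{Isom}}

\title[Schottky semigroups and groups of large exponent]{Schottky semigroups and Schottky groups of large critical exponent in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mercat proved that the entropy of a non-elementary semigroup of isometries of a Gromov-hyperbolic space with compact closure is the supremum of the critical exponents of its Schottky subsemigroups. We prove this equality in an arbitrary metric space, assuming only that the semigroup contains a Schottky semigroup of rank two. We then determine what remains true for Schottky \emph{groups}. They reach at least half of the entropy, and the constant $1/2$ is optimal: there are hyperbolic groups in which every subgroup of infinite index has exponent at most $1/2+\epsilon$ times that of the group. Finally, discrete free groups of isometries of $\Hy^n$, $n\ge4$, have exponent at most $n-1-1/4225$. This solves the gap problem in the dimensions left open by Bowen.
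\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a discrete non-elementary subgroup $\Gamma$ of $SL(2,\R)$, acting on the hyperbolic plane with base point $o$. The size of its orbits is measured by the following number.

\begin{define}
The \textbf{critical exponent} of $\Gamma$ is
\[ \delta_\Gamma:=\limsup_{R\to\infty}\frac1R\log\#\bigl(\Gamma o\cap B(o,R)\bigr). \]
\end{define}

The same formula makes sense for any set of isometries of a metric space. It is easiest to study for a Schottky semigroup, whose generators send a common domain to disjoint pieces of itself. The Schottky subsemigroups of $\Gamma$ suffice to recover $\delta_\Gamma$. Mercat showed that this requires neither inverses nor discreteness, provided that $\delta_\Gamma$ is replaced by the entropy $h_\Gamma$, which counts only separated points of the orbit.

\begin{thm}[{\cite[Th\'eor\`eme 1.3]{Mer}}]\label{mercat}
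Let $X$ be a proper Gromov-hyperbolic space with compact boundary. If a semigroup $\Gamma\subseteq\Isom(X)$ has at least two limit points, then $h_\Gamma$ is the supremum of the critical exponents of its Schottky subsemigroups.
\end{thm}

Two questions arise. Which hypotheses are needed? And how much is lost, when $\Gamma$ is a group, if one asks for Schottky subgroups? We answer both.

\subsection{Presentation of the results}

The definitions are in Section~\ref{setting}; for proper spaces they agree with those of \cite{Mer}. An empty supremum is $0$. Our first result is that no hypothesis on the space is needed.

\begin{thm}\label{main}
Let $X$ be any metric space and $\Gamma$ a semigroup of isometries of $X$. If $\Gamma$ contains a Schottky semigroup of rank two, then
\[ \sup\{\delta_{\Gamma'} : \Gamma'\subseteq\Gamma \text{ a Schottky semigroup}\}=h_\Gamma . \]
Otherwise this supremum is $0$.
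\end{thm}

\begin{cor}\label{hyp}
The equality of Theorem~\ref{main} holds for every semigroup with at least two limit points in any Gromov-hyperbolic metric space.
\end{cor}

Yang \cite{Yan} found free subsemigroups of almost full exponent in groups acting properly on a geodesic space with a contracting element. There are versions with a potential, due to Paulin, Pollicott and Schapira \cite{PPS}, and for convergence groups, due to Skenderi \cite{Ske}. These three results concern discrete groups. Das, Simmons and Urba\'nski \cite{DSU} proved the Bishop--Jones dimension formula for semigroups in non-proper hyperbolic spaces, and Corollary~\ref{hyp} is close to their work. Theorem~\ref{main} assumes neither hyperbolicity, nor geodesics, nor properness of the space or of the action.

For groups we obtain the following.

\begin{thm}\label{groups}
Let $X$ be any metric space and $\Gamma$ a group of isometries of $X$ containing a Schottky group of rank two. Then
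\[ \sup\{\delta_{\Gamma'} : \Gamma'\subseteq\Gamma \text{ a Schottky group}\}\ \ge\ \tfrac12\,h_\Gamma . \]
\end{thm}

For discrete torsion-free groups in proper hyperbolic spaces this is \cite[Corollaire 1.9]{Mer}. Coulon, Louvaris, Wise and Yehuda \cite{CLWY} proved such a bound for proper actions on proper geodesic hyperbolic spaces, with strict inequality when the action is divergent. One may therefore hope for a better constant, at least for hyperbolic groups. There is none.

\begin{thm}\label{sharp}
For every $\epsilon>0$ there is a torsion-free non-elementary hyperbolic group $G$, acting on one of its Cayley graphs, such that
\[ \delta_H\le\left(\tfrac12+\epsilon\right)\delta_G \]
for every subgroup $H$ of infinite index, and for every free subgroup $H$.
\end{thm}

\begin{cor}\label{equality}
There is a discrete group of isometries of a proper metric space, with entropy $1$, for which equality holds in Theorem~\ref{groups}.
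\end{cor}

A gap below $\delta_G$ was known for quaternionic and octonionic lattices \cite{Cor} and for hyperbolic groups with property~(T) \cite{CDS}. By \cite{CLWY}, every number in $[0,\delta_G/2]$ is the exponent of a subgroup of the hyperbolic group $G$. So the gap in Theorem~\ref{sharp} is asymptotically the largest possible.

In real hyperbolic space, whether Schottky groups can approach the full exponent is the gap problem \cite[Problem 10.27]{Kap}, recalled in \cite[Section 7]{Mer}. For classical Schottky groups there is a gap in all dimensions $n\ge3$ \cite{PS,Doy}. For general free groups there is none in dimensions $2$ and $3$. Bowen \cite{Bow} proved a gap, depending on $n$, in even dimensions $n\ge4$. He asked about odd dimensions, and about the behaviour of the Cheeger constant as $n\to\infty$.

\begin{thm}\label{gap}
Let $n\ge4$ and let $\Gamma$ be a discrete free subgroup of $\Isom(\Hy^n)$. Then the Cheeger constant of $\Gamma\backslash\Hy^n$ is at least $2\sqrt n/65$, and
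\[ \delta_\Gamma\le n-1-\frac1{4225}. \]
\end{thm}

\subsection{Organisation of the article}

Section~\ref{setting} contains the definitions. In Section~\ref{contracting} we attach a height function to a contracting isometry; it replaces hyperbolicity. We use it to prove Theorem~\ref{main} and Corollary~\ref{hyp} in Section~\ref{construction}, and Theorem~\ref{groups} in Section~\ref{subgroups}. Section~\ref{optimal} proves Theorem~\ref{sharp} and Corollary~\ref{equality} by means of random groups. Section~\ref{real}, which is independent of the others, proves Theorem~\ref{gap}.

\section{The setting}\label{setting}

We fix a metric space $X$ and a base point $o$. Isometries are bijective. We write $|g|:=d(o,go)$ and $(x|y):=\frac12(d(o,x)+d(o,y)-d(x,y))$.

\subsection{Schottky semigroups and groups}

Two subsets $A,B\subseteq X$ are \textbf{Gromov-disjoint} if their closures are disjoint and $(x|y)$ is bounded on $A\times B$. This does not depend on $o$, so it is preserved by isometries.

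\begin{define}
A finite set $S$ of isometries generates a \textbf{Schottky semigroup} of rank $\#S$, with domain $X_+\subseteq X$, if:
\begin{enumerate}
\item the sets $sX_+$ ($s\in S$) and $X\setminus X_+$ are pairwise Gromov-disjoint;
\item the \emph{free region} $X_+\setminus\bigcup_s sX_+$ has non-empty interior;
\item for each $R$, only finitely many words $w$ in $S$ satisfy $|w|\le R$.
\end{enumerate}
It generates a \textbf{Schottky group} of rank $\#S$ if there are pairwise Gromov-disjoint sets $X_s^\pm$ with $s(X\setminus X_s^-)\subseteq X_s^+$, if the free region $X\setminus\bigcup_s(X_s^+\cup X_s^-)$ has non-empty interior, and if (3) holds for reduced words in $S\cup S^{-1}$.
\end{define}

Distinct (reduced) words send the free region to disjoint sets. Hence Schottky semigroups and groups are free, and (3) is automatic when $X$ is proper. If $o$ lies in the free region, counting the positive words of a given length gives
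\begin{equation}\label{lower}
\delta_{\langle S\rangle}\ge\frac{\log\#S}{\max_{s\in S}|s|}.
\end{equation}

\subsection{Entropy}

A set is $r$-separated if its distinct points are at distance greater than $r$.

\begin{define}
Let $N_r(R)$ be the supremum of the cardinalities of the $r$-separated subsets of $\Gamma o\cap B(o,R)$. The \textbf{entropy} of $\Gamma$ is
\[ h_\Gamma:=\inf_{r>0}h^r_\Gamma,\qquad\text{where }\ h^r_\Gamma:=\limsup_{R\to\infty}\frac1R\log N_r(R). \]
\end{define}

This is the modified Poincar\'e exponent of \cite{DSU}. It equals $\delta_\Gamma$ for a group acting metrically properly.

\begin{rem}
In \cite{Mer} the entropy is the supremum of the exponents of the separated subsets of $\Gamma o$. The two definitions agree when $X$ is proper. Indeed, let $\epsilon,r>0$ and let $\Sigma$ be a maximal $r$-separated subset of $\Gamma o$. The balls of radius $r$ centred on $\Sigma$ cover $\Gamma o$ and are isometric to one compact set. So each contains boundedly many points of any $\epsilon$-separated set. Thus $h_\Gamma^\epsilon\le\delta_\Sigma\le h^r_\Gamma$, and all these numbers coincide.

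In a non-proper space one has to take large $r$. Let $F_2\times\Z$ act on the product of the Cayley tree of $F_2$ with $\Z$, where $\Z$ carries the $\{0,1\}$-valued metric. This space is hyperbolic. The orbit is separated and has infinite exponent, while $h_\Gamma=\log3$.
\end{rem}

Here is the easy inequality of Theorem~\ref{main}.

\begin{lem}\label{easy}
If $\Gamma'\subseteq\Gamma$ is a Schottky semigroup, then $\delta_{\Gamma'}\le h_\Gamma$.
\end{lem}

\begin{proof}
Write two words as $w=vu$ and $w'=vu'$, with $v$ their longest common prefix. Either one of $u,u'$ is empty, or they start with different letters. Since $o$ is at a fixed distance from a point of $X_+$, condition (1) gives $(uo|u'o)\le C$ for a constant $C$. Hence
\[ d(wo,w'o)\ge|u|+|u'|-2C. \]
The word $w'$ is determined by $w$, $u$ and $u'$. By (3), the number of words $w'$ with $d(wo,w'o)\le r$ is therefore at most some $M(r)$, independent of $w$. So a maximal $r$-separated subset of $\Gamma'o\cap B(o,R)$ contains at least a proportion $1/M(r)$ of this set.
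\end{proof}

\section{Contracting isometries}\label{contracting}

Call an isometry \textbf{contracting} if it generates a Schottky semigroup of rank one. In this section $\Gamma$ is a semigroup with the following property.
\begin{quote}
$(\star)$\quad There are $a,b\in\Gamma$ such that $a$ is contracting, with domain $X_+$, and $b(aX_+)\cap aX_+=\emptyset$.
\end{quote}
The generators of a Schottky semigroup of rank two satisfy $(\star)$, since $baX_+\subseteq bX_+$.

The translates of $X_+$ cut $X$ into slices. The next lemma says that a shortest route between distant slices passes near the orbit of $a$. It is a metric form of the constriction property of \cite{ACT}.

\begin{lem}\label{height}
After replacing $a$ by a positive power, there are $K\ge1$ and $\pi:X\to\Z$ with the following properties, where $z_i:=a^io$ and $\ell:=|a|$.
\begin{enumerate}
\item[(G1)] $\pi(o)=0$ and $\pi(ax)=\pi(x)+1$.
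\item[(G2)] If $\pi(x)<i<\pi(y)$, then $d(x,z_i)+d(z_i,y)\le d(x,y)+K$.
\item[(G3)] $\ell\ge10K$ and $|b|\le K$.
\item[(G4)] If $\pi(x)\ge1$, then $\pi(bx)\le0$.
\end{enumerate}
If the original isometries satisfy $b(X\setminus a^{-1}X_+)\subseteq X_+$, we also have:
\begin{enumerate}
\item[(G5)] If $\pi(x)\le-1$, then $\pi(bx)\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C$ bound $(x|y)$ for $x\notin X_+$ and $y\in aX_+$. The sets $a^nX_+$, $n\in\Z$, decrease. If $x\notin a^nX_+$ and $y\in a^{n+1}X_+$, then
\[ d(x,a^no)+d(a^no,y)\le d(x,y)+2C. \]
Both $X\setminus X_+$ and $aX_+$ are non-empty, and $|a^n|\to\infty$ as $n\to\pm\infty$. So no point lies in all the sets $a^nX_+$, and no point lies in none of them. Thus $\pi_0(x):=\max\{n:x\in a^nX_+\}$ is an integer, and $\pi_0(ax)=\pi_0(x)+1$.

Put $K:=\max(1,2C,|b|)$. Choose an odd $q\ge3$ with $q>2|\pi_0(o)|$ and $|a^q|\ge10K$. Let $\pi(x)$ be the integer nearest to $\pi_0(x)/q$. Then $\pi(x)\ge1$ implies $x\in aX_+$, and $\pi(x)\le-1$ implies $x\notin a^{-1}X_+$. This gives (G4), (G5), and (G2) for $i=0$. After replacing $a$ by $a^q$, properties (G1) and (G3) hold, and (G2) follows for all $i$ by translation.
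\end{proof}

We keep this notation and put $P_j:=\{x:\pi(x)\ge j\}=a^jP_0$. Crossing nested translates of these sets costs distance.

\begin{lem}\label{nest}
Let $g_1,\dots,g_n$ be isometries with $g_{i+1}P_3\subseteq g_iP_5$ for $i<n$. If $x\notin g_1P_3$ and $y\in g_nP_5$, then $d(x,y)\ge8Kn$.
\end{lem}

\begin{proof}
We have $y\in g_1P_5$. Two applications of (G2) give
\[ d(x,y)\ge d(g_1z_3,y)-K\ge\ell+d(g_1z_4,y)-2K\ge d(g_1z_4,y)+8K. \]
If $n>1$, the point $g_1z_4$ is outside $g_1P_5\supseteq g_2P_3$, and we conclude by induction.
\end{proof}

Taking for the $g_i$ powers of $a$ whose exponents increase by $2$, we see that $\pi(y)-\pi(x)\ge2n+1$ implies $d(x,y)\ge8Kn$. Hence
\begin{equation}\label{lip}
|\pi(x)-\pi(y)|\le2+\frac{d(x,y)}{4K}\qquad\text{for all }x,y\in X.
\end{equation}
Together with (G2), this shows that
\begin{equation}\label{disj}
gP_5\text{ and }X\setminus gP_3\text{ are Gromov-disjoint for every isometry }g.
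\end{equation}
The proof of \eqref{lip} does not use $b$. So the powers of any contracting isometry move $o$ at linear speed, and a Schottky semigroup of rank one has exponent $0$. This proves the last sentence of Theorem~\ref{main}.

The next lemma is a version of Behrstock's inequality \cite{Beh}.

\begin{lem}\label{forward}
Let $g$ be an isometry with $\pi(g^{-1}o)\le0$. Then
\begin{equation}\label{add}
d(o,gx)\ge|g|+d(o,x)-3\ell\qquad\text{for all }x\in P_2.
\end{equation}
If moreover $\pi(go)\ge-3$ and $|g|>6\ell$, then $gP_2\subseteq P_{-4}$.
\end{lem}

\begin{proof}
By (G2) with $i=1$,
\[ d(o,gx)=d(g^{-1}o,x)\ge d(g^{-1}o,z_1)+d(z_1,x)-K\ge|g|+d(o,x)-3\ell. \]
Suppose that $\pi(go)\ge-3$, and that $\pi(gx)\le-5$ for some $x\in P_2$. Then (G2) with $i=-4$ gives
\[ d(o,x)=d(go,gx)\ge|g|+d(o,gx)-9\ell. \]
Adding the two inequalities yields $|g|\le6\ell$.
\end{proof}

Two such isometries of comparable size send $P_3$ to disjoint sets, unless they send $o$ to nearby points.

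\begin{lem}\label{apart}
Suppose that $\pi(g^{-1}o)\le0$, $\pi(g'^{-1}o)\le0$ and $\bigl||g|-|g'|\bigr|\le\ell$. If $gP_3\cap g'P_3\ne\emptyset$, then $d(go,g'o)\le9\ell$.
\end{lem}

\begin{proof}
Let $gx=g'x'$ with $x,x'\in P_3$. By \eqref{add} applied to $g'$,
\[ |g'|+d(o,x')-3\ell\le d(o,gx)\le|g|+d(o,x), \]
so $d(o,x')\le d(o,x)+4\ell$. Put $y:=g^{-1}g'o$. Then $d(o,y)=d(go,g'o)$ and $d(y,x)=d(o,x')$.

If $\pi(y)\ge2$, then \eqref{add} gives $|g'|\ge|g|+d(o,y)-3\ell$, so $d(o,y)\le4\ell$. If $\pi(y)\le1$, then (G2) with $i=2$ gives
\[ d(o,x')=d(y,x)\ge d(o,y)+d(o,x)-5\ell, \]
so $d(o,y)\le9\ell$.
\end{proof}

\section{Construction of a large Schottky semigroup}\label{construction}

\subsection{The selection}

The main step turns any separated subset of $\Gamma$ into a ping-pong family, at a polynomial cost. We multiply on the left by a power of $a$, chosen by the pigeonhole principle as in \cite[Section 4.6]{Mer}, and then on the right by $b$. No compactness is involved.

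\begin{prop}\label{select}
Assume $(\star)$ and let $R\ge1$. Let $E\subseteq\Gamma$ be a finite set such that $|g|\le R$ and $d(go,g'o)>15\ell$ for all distinct $g,g'\in E$. Then there is $F\subseteq\Gamma$ such that:
\begin{enumerate}
\item $\#F\ge\#E/(R+5)^2-1$;
\item $|g|\le R+8\ell$ for all $g\in F$;
\item the sets $gP_3$, $g\in F$, are pairwise disjoint and contained in $P_3$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{lip}, $\pi(go)$ takes at most $R+5$ values on $E$. Keep only the elements with the most frequent value $j$. If $j\le-2$, replace each $g$ by $a^{-j-1}g\in\Gamma$. This preserves the mutual distances of the points $go$. By (G2) with $i=j+1$,
\[ |a^{-j-1}g|=d(z_{j+1},go)\le|g|+K. \]
In all cases we now have $\pi(go)\ge-1$ and $|g|\le R+K$.

Next, replace $g$ by $gb$ whenever $\pi(g^{-1}o)\ge1$. By (G4), all elements now satisfy $\pi(g^{-1}o)\le0$. Each point $go$ has moved by at most $K$. So $\pi(go)\ge-3$ by \eqref{lip}, $|g|\le R+2K$, and the points $go$ are $14\ell$-separated.

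At most $R+5$ intervals of length $\ell$ cover $[0,R+2K]$. Keep the elements for which $|g|$ lies in the most populated one. At most one of them has $|g|\le6\ell$; discard it. By Lemmas~\ref{forward} and~\ref{apart}, the sets $gP_3$ are now pairwise disjoint and contained in $P_{-4}$. The elements $a^7g$ form the required set $F$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We prove the equality under the weaker hypothesis $(\star)$. Let $F$ be a non-empty set given by Proposition~\ref{select}. Put $S:=\{ga^7:g\in F\}$ and take $P_{-2}$ as domain.

For $s=ga^7$ we have $sP_{-2}=gP_5$. The set $X\setminus gP_3$ contains $X\setminus P_{-2}$ and all the other sets $g'P_5$. So condition (1) in the definition of a Schottky semigroup follows from \eqref{disj}. By \eqref{lip} the free region contains $B(o,K)$, which gives (2).

For (3), let $w=s_1\cdots s_n$ with $s_i=f_ia^7$ and $f_i\in F$. Put $g_i:=s_1\cdots s_{i-1}f_i$. Since $f_{i+1}P_3\subseteq P_{-2}$, we have $g_{i+1}P_3\subseteq g_iP_5$. Also $o\notin g_1P_3$ and $wo\in g_nP_5$. Lemma~\ref{nest} gives $|w|\ge8Kn$.

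Thus $S$ generates a Schottky subsemigroup of $\Gamma$. By \eqref{lower}, its exponent is at least $\log\#F/(R+15\ell)$. We may take $\#E=N_{15\ell}(R)$, or $\#E$ arbitrarily large if this number is infinite. Letting $R$ vary, the supremum of the exponents is at least $h_\Gamma^{15\ell}\ge h_\Gamma$. Lemma~\ref{easy} gives the opposite inequality. \qed

\subsection{The case of a hyperbolic space}

Recall that $X$ is hyperbolic if, for some $\kappa\ge0$, the inequality $(x|z)\ge\min\{(x|y),(y|z)\}-\kappa$ holds at every base point. The limit points of $\Gamma$ are the limits in the Gromov boundary of sequences in $\Gamma o$.

\begin{proof}[Proof of Corollary~\ref{hyp}]
\emph{First case: there are a limit point $\xi$ and $b\in\Gamma$ with $b\xi\ne\xi$.} We check $(\star)$. Choose $g_n\in\Gamma$ with $g_no\to\xi$. Then also $g_nbo\to\xi$. If $g_n^{-1}o\to\xi$, then $(g_nb)^{-1}o\to b^{-1}\xi\ne\xi$. So, replacing $g_n$ by $g_nb$ if necessary and passing to a subsequence, we may assume that $(g_no|g_n^{-1}o)\le C$ for all $n$.

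As in \cite{Mer}, put
\[ X_g:=\{x:d(x,go)\le d(x,o)\}=\{x:(x|go)\ge|g|/2\}. \]
This closed set avoids the open ball of radius $|g|/2$ about $o$, and $g(X\setminus X_{g^{-1}})\subseteq X_g$. Let $g=g_n$ with $|g|>2C+4\kappa$. For $x\in X_g$ and $y\in X_{g^{-1}}$, hyperbolicity gives $(x|y)\le C+2\kappa$, hence $d(x,y)\ge|g|-2C-4\kappa>0$. So $X_g$ and $X_{g^{-1}}$ are Gromov-disjoint. Taking $x=g^ko$ and $y=g^{-1}o$ gives $|g^{k+1}|\ge|g^k|+|g|-2C-4\kappa$. Therefore $g$ is contracting with domain $X_+=X\setminus X_{g^{-1}}$, and $gX_+\subseteq X_g$.

Any sequence of points $x_n\in X_{g_n}$ converges to $\xi$. Since $b\xi\ne\xi$, the sets $bX_{g_n}$ and $X_{g_n}$ are disjoint for large $n$. This is $(\star)$ with $a=g_n$.

\emph{Second case: $\Gamma$ fixes two limit points $\xi\ne\xi'$.} By Lemma~\ref{easy} it suffices to show that $h_\Gamma=0$. Let $p_n\to\xi$ and $q_n\to\xi'$. For $g\in\Gamma$, the sequences $g^{-1}p_n$ and $g^{-1}q_n$ have the same limits. So $\limsup_n(g^{-1}p_n|g^{-1}q_n)$ is bounded independently of $g$. Hence there is $C$ such that, for any finite subset of $\Gamma o$, we can find $p,q$ with $d(p,x)+d(x,q)\le d(p,q)+C$ for all $x$ in the subset. The four-point inequality
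\[ d(x,y)+d(p,q)\le\max\{d(x,p)+d(y,q),\ d(y,p)+d(x,q)\}+2\kappa \]
then gives $d(x,y)\le|d(p,x)-d(p,y)|+C+2\kappa$ on the subset. Thus $N_r(R)\le2R+1$ for $r\ge C+2\kappa+1$.
\end{proof}

\section{Schottky subgroups}\label{subgroups}

To obtain a group, we pair up the sets produced by Proposition~\ref{select}. Each generator uses two of them, which accounts for the factor $1/2$.

\begin{proof}[Proof of Theorem~\ref{groups}]
Let $a,b\in\Gamma$ generate a Schottky group of rank two. They generate a Schottky semigroup with domain $X_+:=X\setminus(X_a^-\cup X_b^-)$, so $(\star)$ holds. If $ax\notin X_+$, then $x\in X_a^-$, and so $bx\in X_b^+\subseteq X_+$. Thus Lemma~\ref{height} applies, including (G5). With the notation of that lemma, $u:=a^5ba^{-5}$ satisfies $u(X\setminus P_5)\subseteq P_5$.

Take $F$ from Proposition~\ref{select}, and choose $\lfloor\#F/2\rfloor$ disjoint pairs $(f,f')$ in $F$. For each pair put
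\[ t:=fuf'^{-1},\qquad f_t:=f,\qquad f_{t^{-1}}:=f'. \]
Each letter $\tau=t^{\pm1}$ sends $X\setminus f_{\tau^{-1}}P_5$ into $f_\tau P_5$. The sets $f_\tau P_5$ are pairwise Gromov-disjoint by \eqref{disj}, and they avoid $B(o,K)$.

Let $w=\tau_1\cdots\tau_n$ be a reduced word, and put $g_i:=\tau_1\cdots\tau_{i-1}f_{\tau_i}$. Since $f_{\tau_{i+1}}P_3$ is disjoint from $f_{\tau_i^{-1}}P_5$, we have $g_{i+1}P_3\subseteq g_iP_5$. Also $o\notin g_1P_3$ and $wo\in g_nP_5$. Lemma~\ref{nest} gives $|w|\ge8Kn$.

So the elements $t$ generate a Schottky group. As $|t|\le2R+27\ell$, its exponent is at least $\log\lfloor\#F/2\rfloor/(2R+27\ell)$ by \eqref{lower}. Letting $E$ and $R$ vary as before gives the lower bound $h_\Gamma/2$.
\end{proof}

\section{Optimality of the constant $1/2$}\label{optimal}

The groups of Theorem~\ref{sharp} are random triangular groups of density just below $1/2$. Let $S$ consist of $n$ letters and their inverses, and put $m:=2n$. Fix $0<\eta<1/4$. Take each cyclically reduced word of length three as a relator, independently, with probability $q:=n^{-3/2-\eta}$, and call the resulting group $G$. With probability tending to $1$ as $n\to\infty$, the group $G$ is infinite, torsion-free and hyperbolic. This goes back to \.Zuk \cite{Zuk} and Ollivier; for this exact model see \cite[Theorem 2]{AFL}.

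We write $\lesssim$ for an inequality up to a factor depending at most on $\eta$. The goal is the following estimate.

\begin{prop}\label{norm}
With probability tending to $1$, for every infinite transitive right $G$-set $V$, the operator $Af(x):=\sum_{s\in S}f(xs)$ on $\ell^2(V)$ satisfies
\[ \|A\|\lesssim m^{1/2+\eta}(\log m)^2. \]
\end{prop}

\.Zuk's spectral method gives only about $m^{3/4}$. We improve this by counting triangles in two ways. We use the fact that, in a random link, even small sets span roughly the expected number of edges.

\subsection{The link}

Let $\mathcal T$ be the multiset of triples $(s,t,u)\in S^3$ formed by the three cyclic permutations of each relator and the three of its inverse. Thus $stu=1$ in $G$. Let $L(s,s')$ be the number of triples with first entry $s$ and last entry $s'^{-1}$. The matrix $L$ is symmetric. Its row sum $w(s)$ is also the number of triples with middle entry $s$, and $w(s^{-1})=w(s)$. Put
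\[ p:=6q(m-2),\qquad D:=pm,\qquad Q:=\frac{\log m}{p}. \]
Then $D$ has order $m^{1/2-\eta}$, and $Q$ has order $m^{1/2+\eta}\log m$.

\begin{lem}\label{link}
There is a constant $C_0$ such that, with $\theta:=C_0\sqrt{(\log m)/D}$, the following hold with probability tending to $1$.
\begin{enumerate}
\item[(R1)] $|w(s)-D|\le\theta D$ for all $s\in S$.
\item[(R2)] $\|L-pJ\|\le\theta D$, where $J$ is the all-ones matrix.
\item[(R3)] For all $I,I'\subseteq S$,
\[ \bigl|\langle L\one_I,\one_{I'}\rangle-p|I||I'|\bigr|\le\tfrac12p|I||I'|+C_0(|I|+|I'|)\log m. \]
\end{enumerate}
\end{lem}

\begin{proof}
We have $L=\sum_r\xi_rL_r$, where $r$ runs over the cyclically reduced words of length three and the $\xi_r$ are independent Bernoulli variables. Each $L_r$ is the adjacency matrix of a loopless multigraph with three edges. The expectation of $L(s,s')$ is $0$ if $s'=s$, is $p+6q$ if $s'=s^{-1}$, and is $p$ otherwise. So the absolute row sums of $\mathbb EL-pJ$ are at most $1$ for large $m$.

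For $Z=\sum_r\xi_rc_r$ with $0\le c_r\le6$, Bernstein's inequality reads
\[ \mathbb P(|Z-\mathbb EZ|\ge t)\le2\exp\bigl(-t^2/(12\,\mathbb EZ+4t)\bigr). \]
With $Z=w(s)$ and $t=\theta D/2$, this gives (R1) when $C_0$ is large. For (R3), take $Z=\langle L\one_I,\one_{I'}\rangle$ and $t=\frac14\mathbb EZ+156(|I|+|I'|)\log m$. The probability is at most $2e^{-t/52}\le2m^{-3(|I|+|I'|)}$. The sum of these bounds over all non-empty $I,I'$ tends to $0$.

For (R2), the centred matrices $Z_r=(\xi_r-q)L_r$ have norm at most $3$. Bounding the norm by the row sums gives $\sigma^2:=\|\sum_r\mathbb EZ_r^2\|\le3(D+1)$. The matrix Bernstein inequality \cite[Theorem 1.4]{Tro} states that
\[ \mathbb P\Bigl(\bigl\|\textstyle\sum_rZ_r\bigr\|\ge t\Bigr)\le2m\exp\bigl(-t^2/(2\sigma^2+2t)\bigr). \]
We take $t=\theta D/2$.
\end{proof}

\subsection{Infinite Schreier graphs}

The rest of the proof of Proposition~\ref{norm} is deterministic. We assume (R1)--(R3), take $m$ so large that $\theta<1/8$, and fix $V$. We begin with \.Zuk's argument \cite{Zuk}.

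\begin{lem}\label{zuk}
We have $\|A\|^2\lesssim mQ$.
\end{lem}

\begin{proof}
Let $\tau:=\sum_sw(s)$. Write a function $\phi:S\to\R$ as $c+\phi_0$, with $c$ constant and $\sum_sw(s)\phi_0(s)=0$. By (R1), $|\sum_s\phi_0(s)|\le\theta\sqrt m\,\|\phi_0\|$. By (R2) and (R1),
\[ \langle L\phi_0,\phi_0\rangle\le(\theta^2+\theta)D\|\phi_0\|^2\le4\theta\sum_sw(s)\phi_0(s)^2. \]
Hence
\[ \langle L\phi,\phi\rangle\le\tau c^2+4\theta\Bigl(\sum_sw(s)\phi(s)^2-\tau c^2\Bigr). \]

Let $Mf(x):=\tau^{-1}\sum_sw(s)f(xs)$, a self-adjoint Markov operator. Apply the last inequality to $\phi(s)=f(xs)$, for which $c=Mf(x)$, and sum over $x\in V$. Since $stu=1$ for every triple, the left sides add up to $\tau\langle Mf,f\rangle$. We obtain
\[ M\le M^2+4\theta(1-M^2). \]
So every spectral value of $M$ other than $1$ is at most $8\theta$. If $1$ were in the spectrum it would be isolated, hence an eigenvalue. An eigenfunction would be constant on $V$, which is impossible as $V$ is infinite.

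For $f\ge0$, (R1) now gives $\langle Af,f\rangle\le3m\langle Mf,f\rangle\le24\theta m\|f\|^2$. So $\|A\|\le24\theta m$, and $\theta^2m^2=C_0^2mQ$.
\end{proof}

For $U,W,Z\subseteq V$ and $x\in V$, put
\[ W(x):=\{s\in S:xs\in W\},\qquad d_W(x):=|W(x)|,\qquad e(U,W):=\sum_{x\in U}d_W(x). \]
Then $e(U,W)=e(W,U)$. Let $T(U,W,Z)$ be the number of pairs $(x,(s,t,u))\in U\times\mathcal T$ with $xs\in W$ and $xst\in Z$. As $\mathcal T$ is invariant under cyclic permutation and inversion, $T$ is symmetric in its three arguments. Moreover
\[ T(U,W,Z)=\sum_{x\in U}\langle L\one_{W(x)},\one_{Z(x)}\rangle, \]
and (R3) applies to each term.

\begin{lem}\label{sparse}
There is a constant $C_1$ such that $e(W,W)\le C_1Q|W|$ for all finite $W\subseteq V$.
\end{lem}

\begin{proof}
By (R1), $T(W,W,V)\ge\frac12D\,e(W,W)$. By (R3) and Lemma~\ref{zuk},
\[ T(V,W,W)\le\tfrac32p\|A\one_W\|^2+2C_0m|W|\log m\lesssim DQ|W|. \]
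These two numbers of triangles are equal.
\end{proof}

We now extend this bound to two sets of different sizes.

\begin{lem}\label{mixing}
We have $e(U,W)\lesssim Q\sqrt{|U||W|}$ for all finite $U,W\subseteq V$.
\end{lem}

\begin{proof}
Suppose first that $d_W\le2C_1Q$ on $W$. By (R3),
\begin{align*}
T(U,W,W)&\ge\tfrac12p\sum_{x\in U}d_W(x)^2-2C_0\,e(U,W)\log m,\\
T(W,U,W)&\le\tfrac32p\sum_{x\in W}d_U(x)d_W(x)+C_0\bigl(e(U,W)+e(W,W)\bigr)\log m.
\end{align*}
Comparing and dividing by $p$ gives $\sum_{x\in U}d_W(x)^2\lesssim Q\,e(U,W)+Q^2|W|$. By Cauchy--Schwarz,
\[ e(U,W)^2\lesssim Q|U|\,e(U,W)+Q^2|U||W|, \]
and therefore
\begin{equation}\label{layer}
e(U,W)\lesssim Q\bigl(|U|+\sqrt{|U||W|}\bigr).
\end{equation}

In general we may assume $0<|U|\le|W|$. Put $W_0:=W$ and $W_{i+1}:=\{x\in W_i:d_{W_i}(x)>2C_1Q\}$. By Lemma~\ref{sparse}, $|W_{i+1}|\le|W_i|/2$. Let $k$ be the first index with $|W_k|\le|U|$. For $i<k$, inequality \eqref{layer} applies to $W_i\setminus W_{i+1}$ and gives
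\[ e(U,W_i\setminus W_{i+1})\lesssim2^{-i/2}Q\sqrt{|U||W|}. \]
Finally, $e(U,W_k)\le e(U\cup W_k,U\cup W_k)\le2C_1Q|U|$. Summing proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{norm}]
We use a dyadic decomposition, as in \cite{BL}. Let $f\ge0$ have finite support. Put $V_i:=\{2^i\le f<2^{i+1}\}$ and $k:=\lceil\log_2m\rceil$. Consider the sum $\langle Af,f\rangle=\sum_{x,s}f(x)f(xs)$.

In a term joining $V_i$ to $V_j$ with $|i-j|>k$, one factor is at most $2^{-k}$ times the other. These terms contribute at most $2\cdot2^{-k}m\|f\|^2\le2\|f\|^2$. By Lemma~\ref{mixing}, the others contribute at most
\[ \sum_{|i-j|\le k}2^{i+j+2}e(V_i,V_j)\lesssim Q\sum_{|i-j|\le k}\sqrt{4^i|V_i|}\sqrt{4^j|V_j|}\le(2k+1)Q\|f\|^2. \]
Hence $\|A\|\lesssim Q\log m$.
\end{proof}

\subsection{Critical exponents}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Choose $G$ infinite, torsion-free and hyperbolic, and satisfying Proposition~\ref{norm}. Let $\rho=m^{1/2+\eta+o(1)}$ be the bound given there. We use the Cayley graph with respect to $S$.

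Let $H$ have infinite index and take $V=H\backslash G$, with $x_0$ the trivial coset. The number of elements of $H$ of length $k$ is at most $\langle A^k\one_{x_0},\one_{x_0}\rangle\le\rho^k$. So $\delta_H\le\log\rho$.

Now take $V=G$. The function $A^k\one_{x_0}$ has sum $m^k$, has $\ell^2$-norm at most $\rho^k$, and is supported in the ball of radius $k$. By Cauchy--Schwarz this ball has at least $(m/\rho)^{2k}$ elements. So
\begin{equation}\label{growth}
\delta_G\ge2\log(m/\rho)=(1-2\eta-o(1))\log m.
\end{equation}
In particular $G$ is non-elementary. For $\eta$ small and $m$ large, we get $\delta_H\le(\frac12+\epsilon)\delta_G$.

It remains to see that free subgroups have infinite index. A free subgroup of finite index would be non-trivial, so it would surject onto $\Z$. The Schreier graph of the kernel would be infinite and of linear growth. Its operator $A$ would then have norm $m>\rho$, a contradiction.
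\end{proof}

\begin{proof}[Proof of Corollary~\ref{equality}]
Choose groups $G_k$ as above, for $k\ge1$, with parameters $m_k,\rho_k$ such that $m_k\to\infty$ and $\log\rho_k/\log m_k\to1/2$. Let $\Gamma$ be their free product. Give a non-trivial element of $G_k$ of word length $i$ the length $2k+2i\log(2\rho_k)$, and extend additively over normal forms. This defines a left-invariant metric on $X=\Gamma$ with finite balls. By \eqref{growth},
\[ h_\Gamma=\delta_\Gamma\ge\lim_k\frac{\log(m_k/\rho_k)}{\log(2\rho_k)}=1. \]

Let $Z_k$ be the set of elements whose normal form starts in $G_k$, and choose $1\ne u_k\in G_k$. The sets $Z_k$ are pairwise Gromov-disjoint and avoid the identity. So $u_1u_2$ and $u_3u_4$ generate a Schottky group, and Theorem~\ref{groups} applies.

Let $H\le\Gamma$ be free, and let $A_k$ be the adjacency operator of $G_k$ on $\ell^2(H\backslash\Gamma)$. The stabilisers in $G_k$ are free, so all $G_k$-orbits are infinite and $\|A_k\|\le\rho_k$. Hence
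\[ B:=\sum_{k\ge1}e^{-k}\sum_{i\ge1}(2\rho_k)^{-i}A_k^i \]
has norm less than $1$. Writing the elements of $H$ in normal form gives
\[ \sum_{g\in H}e^{-|g|/2}\le\sum_{j\ge0}\langle B^j\one_{x_0},\one_{x_0}\rangle<\infty. \]
So $\delta_H\le1/2$. With Theorem~\ref{groups}, this forces $h_\Gamma=1$ and equality.
\end{proof}

\section{Free groups in real hyperbolic space}\label{real}

We prove Theorem~\ref{gap}. The principle is Bowen's \cite{Bow}: a set with small boundary inherits $\ell^2$-homology in degree at least two, and a free group cannot carry any. He uses the homology of a lattice, which restricts him to even dimensions. We use instead one two-dimensional reflection group of $\Hy^4$, acting on the frame bundle. Dimensions are counted by mass transport, in the spirit of \cite{Gab}.

\subsection{A reflection group}

Let $W$ be the Coxeter group
\[ W:=\langle s_1,\dots,s_5\mid s_i^2=(s_is_j)^3=1\ \ (i\ne j)\rangle. \]
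We need two classical facts \cite[Appendix D and Theorem 8.2.13]{Dav}.

First, the geometric representation of $W$ is faithful and discrete. It preserves the form $\langle e_i,e_i\rangle=1$, $\langle e_i,e_j\rangle=-\frac12$, which has signature $(4,1)$. So $W$ is a discrete subgroup of $\mathsf G:=\Isom(\Hy^n)$ for every $n\ge4$. The point $o:=(e_1+\dots+e_5)/\sqrt5$ of the hyperboloid satisfies $\cosh d(o,s_io)=7/5$, so $d(o,s_io)<1$.

Second, the Davis complex $Y$ of $W$ is contractible. Any three generators generate an infinite group. So $Y$ is the Cayley graph with one hexagon attached along each coset of each $\langle s_i,s_j\rangle$. A vertex lies in $5$ edges and $10$ hexagons, and an edge lies in $4$ hexagons. What matters is that $1-\frac52+\frac{10}6>0$.

\subsection{Subcomplexes without cycles}

Let $\Gamma\le\mathsf G$ be discrete, free and finitely generated. The group $W$ acts on the right on $\Omega:=\Gamma\backslash\mathsf G$. It preserves the Haar measure $\mu$, since $\mathsf G$ is unimodular.

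Fix a compact set $F\subseteq\Omega$. For $g\in\Omega$, let $Y_g$ consist of the cells of $Y$ all of whose vertices $w$ satisfy $gw\in F$. Then $Y_{gw}=w^{-1}Y_g$. The next lemma is where freeness is used: $Y_g$ looks like a subset of a tree.

\begin{lem}\label{nocycle}
The complex $Y_g$ carries no non-zero real $2$-cycle, even with infinite support.
\end{lem}

\begin{proof}
Lift $g$ to $\mathsf G$, and choose a compact $C\subseteq\mathsf G$ whose image contains $F$. For each vertex $w$ of $Y_g$, choose $\gamma_w\in\Gamma$ with $gw\in\gamma_wC$. Then
\[ \gamma_w^{-1}\gamma_{w'}\in Cw^{-1}w'C^{-1}\qquad\text{and}\qquad w^{-1}w'\in C^{-1}\gamma_w^{-1}\gamma_{w'}C. \]
Both groups are discrete. So the distance from $w$ to $w'$ in $Y$ is bounded in terms of the distance from $\gamma_w$ to $\gamma_{w'}$ in the Cayley tree of $\Gamma$, and conversely. Send each hexagon $\sigma$ of $Y_g$ to the image $\gamma_\sigma$ of one of its vertices. Hexagons sharing an edge have images within some fixed distance $r_0$.

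Let $z$ be a $2$-cycle and $\sigma_0$ a hexagon of $Y_g$. Root the tree at $\gamma_{\sigma_0}$. For $t$ on the sphere of radius $R$, let $z_t$ be the restriction of $z$ to the hexagons sent to $t$ or to a descendant of $t$. Then $z=z_0+\sum_tz_t$, where $z_0$ is a finite chain.

Since $\partial z=0$, each edge in the support of $\partial z_t$ belongs to two hexagons of $Y_g$, one sent into the subtree at $t$ and one sent outside it. Both images are within $r_0$ of $t$. So $\partial z_t$ is a finite $1$-cycle whose diameter is bounded independently of $t$ and $R$. Its distance to $\sigma_0$ tends to infinity with $R$, uniformly in $t$.

The complex $Y$ is contractible and $W$ acts cocompactly. So $\partial z_t=\partial y_t$ for a finite $2$-chain $y_t$ of $Y$, supported within a uniformly bounded distance of $\partial z_t$. Now $z_0+\sum_ty_t$ is a finite $2$-cycle in a contractible $2$-complex, so it is zero. For large $R$, its coefficient on $\sigma_0$ is $z(\sigma_0)$.
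\end{proof}

\subsection{An isoperimetric inequality}

\begin{prop}\label{iso}
For every compact $F\subseteq\Omega$,
\[ \mu(F)\le\frac{13}2\sum_{i=1}^5\mu(F\,\triangle\,Fs_i). \]
\end{prop}

\begin{proof}
Let $\Phi(g,\sigma)\ge0$ be a measurable function of $g\in\Omega$ and of a cell $\sigma$ of $Y$, invariant under $(g,\sigma)\mapsto(gw,w^{-1}\sigma)$. Its \emph{density} is
\[ \int_\Omega\sum_{\sigma\ni1}\frac{\Phi(g,\sigma)}{n_\sigma}\,d\mu(g), \]
where $n_\sigma$ is the number of vertices of $\sigma$. We use the mass transport principle: if cells send non-negative mass to other cells by an invariant rule, the mass sent and the mass received have the same density. Indeed, spreading the mass equally over vertices reduces this to the identity
\[ \sum_w\int\psi(g,1,w)\,d\mu=\sum_w\int\psi(g,w^{-1},1)\,d\mu \]
for an invariant function $\psi$, which follows from the invariance of $\mu$.

Let $v=\mu(F)$, $e$ and $f$ be the densities of the vertices, edges and hexagons of $Y_g$. Call an edge of $Y$ a boundary edge if exactly one of its endpoints is in $Y_g$. The density of boundary edges is $\beta=\frac12\sum_i\mu(F\triangle Fs_i)$. Counting incidences gives
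\begin{equation}\label{count}
5v=2e+\beta,\qquad10v\le6f+10\beta.
\end{equation}
For the inequality, a hexagon that meets $Y_g$ without lying in it has at most $5$ vertices in $Y_g$ and at least $2$ boundary edges. As an edge lies in $4$ hexagons, these hexagons have density at most $2\beta$.

Let $\partial_2=U_2|\partial_2|$ and $\partial_1=U_1|\partial_1|$ be the polar decompositions of the boundary operators on the $\ell^2$-chains of $Y_g$. The $U_k$ are strong limits of polynomials in the $\partial_k$ and their adjoints. So the squares of their matrix entries are measurable and invariant. Let each hexagon $\sigma$ of $Y_g$ send $\langle U_2\sigma,\varepsilon\rangle^2$ to each edge $\varepsilon$ of $Y_g$, and let each vertex $x$ send $\langle U_1\varepsilon,x\rangle^2$.
\begin{itemize}
\item A hexagon sends $1$ in total, since $\partial_2$ is injective by Lemma~\ref{nocycle}.
\item A vertex $x$ sends $1-1/c(x)$, where $c(x)\le\infty$ is the number of vertices of its component. Indeed, $\ker\partial_1^*$ consists of the $\ell^2$ functions that are constant on components.
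\item An edge receives at most $1$, since the image of $\partial_2$ is orthogonal to $(\ker\partial_1)^\perp$.
\end{itemize}
The function $1/c$ has density at most $\beta$. To see this, let each vertex $x$ of a finite component send $1/c(x)$ to every boundary edge of that component; there is at least one such edge.

We obtain $f+v-\beta\le e$. With \eqref{count}, this gives
\[ 10v\le6(e-v+\beta)+10\beta=9v+13\beta. \]
So $v\le13\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
Let $M:=\Gamma\backslash\Hy^n$, and let $\phi\ge0$ be smooth with compact support in $M$. We claim that
\begin{equation}\label{cheeger}
\int_M\phi\le\frac{65}{2\sqrt n}\int_M|\nabla\phi|.
\end{equation}
The support lies in a compact connected submanifold, which lifts to the cover associated with a finitely generated subgroup of $\Gamma$. So we may assume that $\Gamma$ is finitely generated.

Normalise $\mu$ so that $g\mapsto go$ sends it to the Riemannian volume. Apply Proposition~\ref{iso} to the sets $\{g:\phi(go)\ge t\}$ and integrate over $t>0$. This gives
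\[ \int_M\phi\le\frac{13}2\sum_{i=1}^5\int_\Omega|\phi(gs_io)-\phi(go)|\,d\mu(g). \]
Now integrate $\nabla\phi$ along the geodesic from $go$ to $gs_io$, which has length less than $1$. At each time, the tangent vector of this geodesic is distributed according to the Liouville measure. The mean of $|\langle\nabla\phi,\nu\rangle|$ over unit vectors $\nu$ is at most $|\nabla\phi|/\sqrt n$. So each of the five integrals is at most $n^{-1/2}\int_M|\nabla\phi|$, which proves \eqref{cheeger}.

Inequality \eqref{cheeger} is the bound on the Cheeger constant. Applied to $\phi=\psi^2$, it shows that the bottom of the spectrum of $M$ satisfies $\lambda_0\ge n/65^2$. If $\delta_\Gamma\ge(n-1)/2$, then $\lambda_0=\delta_\Gamma(n-1-\delta_\Gamma)$ by \cite[Theorem 2.17]{Sul}. Hence
\[ n-1-\delta_\Gamma\ge\frac{\lambda_0}{n-1}>\frac1{4225}. \]
If $\delta_\Gamma<(n-1)/2$, there is nothing to prove.
\end{proof}

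We have not determined the true size of this gap. Theorem~\ref{sharp} suggests the following question.

\begin{quest}
Is the supremum of the critical exponents of the Schottky subgroups of $\Isom(\Hy^n)$ asymptotic to $n/2$ as $n\to\infty$?
\end{quest}

\end{document}
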